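\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\begin{document}
\title[Liouville systems with arbitrary coupling]{On the topological degree and the solvability\\ of Liouville systems with arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study, on a closed orientable surface $M$ of area one, the system
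$$-\Delta u_i=\sum_{j=1}^n a_{ij}\rho_j\left(\frac{h_je^{u_j}}{\int_M h_je^{u_j}}-1\right),\qquad i=1,\dots,n,$$
where $A=(a_{ij})$ is an arbitrary real symmetric matrix. It includes the sinh-Gordon equation, the Toda systems, and the mean field equation of vortices with finitely many intensities of any size and sign.

For all $\rho$ outside a closed null set depending only on $A$, we express the Leray--Schauder degree as a polynomial in $\chi(M)$ whose coefficients are determined by the Pohozaev quadric. The degree can vanish in genus two.

We then prove that, for the same $\rho$, the system nevertheless has a solution on every surface of positive genus. The proof uses the Hodge theory of configuration spaces.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact connected orientable Riemannian surface without boundary, of area one. The subject of this paper is the Liouville system
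\begin{equation}\label{sys}
-\Delta u_i=\sum_{j=1}^n a_{ij}\rho_j\left(\frac{h_je^{u_j}}{\int_M h_je^{u_j}}-1\right),\qquad \int_Mu_i=0,\qquad i=1,\dots,n.
\end{equation}
Here the $h_i$ are smooth and positive, $\rho\in(0,\infty)^n$, and $A=(a_{ij})\ne0$ is a real symmetric matrix. Nothing else is assumed about $A$.

Such systems describe equilibria of several interacting populations \cite{csw}. If $a_{ij}=\alpha_i\alpha_j$, the solutions are $u_i=\alpha_iu$, where
\begin{equation}\label{ons}
-\Delta u=\sum_{j=1}^n\alpha_j\rho_j\left(\frac{h_je^{\alpha_ju}}{\int_Mh_je^{\alpha_ju}}-1\right).
\end{equation}
This is the equation of equilibrium turbulence for vortices of intensities $\alpha_j$ \cite{pl,ss}, and $\alpha=(1,-1)$ gives the sinh-Gordon equation. Symmetrized Cartan matrices give the Toda systems of gauge theory and of the geometry of holomorphic curves.

The two basic questions on \eqref{sys} are the value of its Leray--Schauder degree $d_\rho$ and its solvability. We first recall the case $n=1$, $a_{11}=1$. Each blow up point then carries the mass $8\pi$ \cite{bm,ls}, and Chen and Lin obtained the following formula, in which $\chi=\chi(M)$.

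\medskip
\noindent\textbf{Theorem A} (\cite{cl}). \emph{If $8k\pi<\rho<8(k+1)\pi$, then $d_\rho=\binom{k-\chi}{k}$. In particular there is a solution when $M$ has positive genus.}
\medskip

For $n\ge2$ the literature deals with special matrices. Jevnikar, Wei and Yang \cite{jwy} computed the degree of the sinh-Gordon equation for $\rho_1<16\pi$ by means of a shadow system. Lee, Li, Wei, Yang and Zhang \cite{llwyz} recently completed this program for the $SU(3)$ Toda system, and Hu, Wang and Zhang \cite{hwz} treated that system on surfaces with boundary. Existence in positive genus for these two problems is due to Battaglia, Jevnikar, Malchiodi and Ruiz \cite{bjmr}. All these works rest on the quantization of the local masses. Lin and Zhang \cite{lz} found the degree for nonnegative matrices satisfying sign conditions on $A^{-1}$. For \eqref{ons} with two general intensities, existence was proved in restricted ranges of $\rho$ in \cite{j,jy}.

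\medskip
Our aim is to extend both statements of Theorem A to every $A$. For $\sigma\in[0,\infty)^n$ we put $|\sigma|=\sum\sigma_i$ and
$$Q(\sigma)=\frac1{4\pi}\langle A\sigma,\sigma\rangle-2|\sigma|.$$
Inequalities between vectors are meant componentwise. With $\|A\|=\max|a_{ij}|$ we have
\begin{equation}\label{min}
\sigma\neq0,\quad Q(\sigma)\ge0\quad\Longrightarrow\quad|\sigma|\ge8\pi/\|A\|.
\end{equation}

We first need a set of critical parameters. Let $T$ be a finite rooted metric tree of positive length, and let $m=(m_1,\dots,m_n)$ be nonnegative measures on $T$. Denote by $\sigma(\xi)$ the $m$-mass of the set of points whose path to the root contains $\xi$. We call $(T,m)$ \emph{balanced} if there is a Lipschitz map $w:T\to(-\infty,0]^n$ such that
\begin{equation}\label{bal}
\sigma\ne0,\quad Q(\sigma)=0,\quad w'=\nabla Q(\sigma)\quad\text{a.e. on }T,\qquad w_i=0\ \text{ on }\operatorname{supp}m_i .
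\end{equation}
The derivative is taken away from the root. Let $\Gamma_A\subset(0,\infty)^n$ be the set of total masses $m(T)$ of balanced trees. For $n=1$, $a_{11}=1$, this is $8\pi\mathbb N$.

\begin{theorem}\label{th1}
The set $\Gamma_A$ is closed in $(0,\infty)^n$ and meets each ray from the origin in a countable set; in particular it has measure zero. The solutions of \eqref{sys} are uniformly bounded as $\rho$ varies in a compact subset of $(0,\infty)^n\setminus\Gamma_A$.
\end{theorem}

Thus $d_\rho$ is defined for $\rho\notin\Gamma_A$. For $k\geq1$ let $\cB_k(\rho)$ be the space, with the $L^1$ topology, of $k$-tuples of nonincreasing paths $\sigma^a:(0,1)\to[0,\infty)^n$ such that
$$\sigma^1+\dots+\sigma^k\le\rho,\qquad\int_0^1Q(\sigma^a(t))\,dt>0\quad(a=1,\dots,k).$$
It does not depend on $M$, and by \eqref{min} it is empty for $k>\|A\||\rho|/8\pi$.

\begin{theorem}\label{th2}
Let $\rho\notin\Gamma_A$. Then $H_*(\cB_k(\rho);\C)$ is finite dimensional. If $e_k(\rho)$ denotes its Euler characteristic, then
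$$d_\rho=1+\sum_{k\ge1}(-1)^k\binom{\chi}{k}e_k(\rho).$$
\end{theorem}

For cooperative systems the coefficients have a finite dimensional description. Call $\tau\in(0,\infty)^n$ \emph{supercritical} if $Q(\sigma)>0$ for some $0\le\sigma\le\tau$.

\begin{theorem}\label{th3}
If $a_{ij}\ge0$ for $i\ne j$, then $e_k(\rho)$ is the Euler characteristic of
$$S_k(\rho)=\{(\tau^1,\dots,\tau^k):\ \tau^1+\dots+\tau^k=\rho,\ \text{each }\tau^a\text{ is supercritical}\}.$$
\end{theorem}

For $n=1$ these sets are convex, and we recover Theorem A. For the sinh-Gordon equation with $\rho\in(8\pi,16\pi)^2$ one finds $e_1=e_2=2$ and $d_\rho=1-3\chi+\chi^2$, in agreement with \cite{jwy}. In general, however, the degree does not decide solvability, even in positive genus.

\begin{corollary}\label{co1}
For \eqref{ons} with $\alpha=(1,2)$ there is a nonempty open set of parameters on which the degree is zero in genus two and negative in every higher genus.
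\end{corollary}

Our main result is that a solution exists all the same.

\begin{theorem}\label{th4}
Let $M$ have positive genus and let $A$ be any symmetric matrix. Then \eqref{sys} has a solution for every $\rho\notin\Gamma_A$ and all smooth positive $h_1,\dots,h_n$.
\end{theorem}

\begin{corollary}
Let $M$ have positive genus. Fix any intensities $\alpha_j$ and any ratios $\rho_1:\dots:\rho_n$. Then \eqref{ons} is solvable for all $|\rho|$ outside a closed countable set independent of $M$ and of the $h_j$.
\end{corollary}

\begin{remark}
On the sphere we obtain existence only when $1-2e_1+e_2\ne0$. We do not claim that $\Gamma_A$ is minimal; when the masses are quantized, a smaller critical set may be available.
\end{remark}

The proof of Theorem \ref{th2} does not construct bubbling solutions. We push the mass to the critical points of a Morse function, in the spirit of Witten \cite{wi}, and compare $d_\rho$ modulo large primes with the degree of a radial system. A localization to disjoint discs was used for $SU(3)$ in \cite{hwz}, and the computation of a degree from low sublevels goes back, for $n=1$, to Malchiodi \cite{ma}.

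For Theorem \ref{th4} we borrow from \cite{bjmr} the idea of projecting $M$ on a circle. There the two species repel each other and are placed on disjoint curves. This is impossible when, for instance, two species repel each other and both attract a third. We use instead a space of abstract clusters over the circle, and we show by Hodge theory that its cycles can be realized by clusters on $M$. An index argument of the type of Fadell and Rabinowitz \cite{fr} then gives the result.

\medskip
Section \ref{s2} contains the blow up analysis and the proof of Theorem \ref{th1}. Section \ref{s3} gives a variational formulation valid for indefinite $A$. In Section \ref{s4} we compute the degree of the radial system, and in Section \ref{s5} we prove Theorems \ref{th2}, \ref{th3} and Corollary \ref{co1}. Theorem \ref{th4} is proved in Section \ref{s6}, except for its Hodge theoretic step, which is given in the Appendix. Homology always has complex coefficients.

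\section{The blow up trees and the a priori bound}\label{s2}

In this section we prove Theorem \ref{th1}. We begin with the structure of the critical set.

\begin{lemma}\label{gamma}
$\Gamma_A$ is closed and meets each ray in a countable set.
\end{lemma}

\begin{proof}
\emph{Closedness.} Take balanced trees whose masses tend to $\rho\in(0,\infty)^n$, rescaled to have length one. By \eqref{min} the number of leaves is bounded. Along a subsequence the topological type is fixed, the edge lengths converge and the measures converge weakly. Then $\sigma$ converges a.e. on the edges that do not collapse. The $w_i$ are equi-Lipschitz and vanish somewhere, so we may assume that they converge uniformly. The limit is a balanced tree of mass $\rho$.

\emph{One may assume that $m$ has finite support.} Consider a short segment issuing from a point of $T$, with arclength $s\in(0,s_0)$, and put $\tau(s)=m((0,s))$. Then $\sigma=\sigma^0\mp\tau$ and $dw/ds=\pm\nabla Q(\sigma)$ a.e., with a constant vector $\sigma^0$ and signs depending on the direction of the segment. Let $I$ be the set of $i$ with $\tau_i(s)>0$ for all $s>0$. After shrinking $s_0$, the other components of $\tau$ vanish.

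For $i\in I$ the zeros of $w_i$ accumulate at $s=0$, so $\partial_iQ(\sigma^0)=0$. Thus $\tau\cdot\nabla Q(\sigma^0)=0$, and $Q(\sigma)=Q(\sigma^0)=0$ gives $\langle A\tau,\tau\rangle=0$. Hence $\tau\cdot\nabla Q(\sigma)=0$ and
$$d(\tau\cdot w)=w\cdot dm\pm\tau\cdot\nabla Q(\sigma)\,ds=0 .$$
So $\tau\cdot w\equiv0$. Since $\tau\ge0\ge w$, we get $w_i\equiv0$ on the segment for $i\in I$. Therefore $\sigma$ takes its values a.e. in the affine space
$$\{\sigma:\ \sigma_j=\sigma_j^0\ \text{for }j\notin I,\quad\partial_iQ(\sigma)=0\ \text{for }i\in I\},$$
on which $Q$ vanishes identically.

By compactness, $T$ can be cut into finitely many intervals, each contained in such a segment. On each of them replace $\sigma$ and $w'$ by their mean values. This moves the mass of the interval to its endpoints and preserves \eqref{bal}.

\emph{Rays.} A balanced tree is now given by edge lengths $l_e>0$ and vertex data $m_v,w_v$. Fix the combinatorial tree and the set of pairs $(v,i)$ with $m_{v,i}>0$; there are countably many choices. Let $o$ be the root and $\rho=\sum m_v$. Summation by parts and the identity $\sigma\cdot\nabla Q(\sigma)=2Q(\sigma)+2|\sigma|$ give
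$$0=\sum_vw_v\cdot m_v=w_o\cdot\rho+2\sum_el_e|\sigma_e|,$$
so $w_o\cdot\rho<0$. In the same way, along any $C^1$ path of such data,
$$0=\sum_vw_v\cdot\dot m_v=w_o\cdot\dot\rho+\sum_el_e\nabla Q(\sigma_e)\cdot\dot\sigma_e=w_o\cdot\dot\rho .$$
If $\rho$ stays on a given ray, it is therefore constant. The data with $\rho$ on this ray form a semialgebraic set, which is a finite union of connected $C^1$ manifolds. So they produce finitely many values of $\rho$.
\end{proof}

Let $G$ be the Green operator of $-\Delta$ with zero mean, and let $G(x,y)$ be its kernel. Put $\mu_i=\mu_i(u)=\rho_ih_ie^{u_i}/\int h_ie^{u_i}$ and $|\mu|=\sum\mu_i$. Then \eqref{sys} reads $u=AG\mu(u)$, and $d_\rho$ is the degree of $u-AG\mu(u)$ in a large ball of $C(M;\R^n)$.

Let $X$ be a smooth vector field, with the $h_i$ positive and $C^1$ near its support. Integrating $\operatorname{div}(\mu_iX)$ and using the symmetry of $A$, we get the Pohozaev identity
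\begin{equation}\label{poh}
\sum_i\int(\operatorname{div}X+X\cdot\nabla\log h_i)\,d\mu_i+\frac12\sum_{i,j}a_{ij}\iint G_X\,d\mu_i\,d\mu_j=0,
\end{equation}
where $G_X=X(x)\cdot\nabla_xG+X(y)\cdot\nabla_yG$. This kernel is bounded, because in isothermal coordinates
\begin{equation}\label{ker}
G_X(x,y)=-\frac{(X(x)-X(y))\cdot(x-y)}{2\pi|x-y|^2}+O(\|X\|_\infty).
\end{equation}

Fix $\e_0=\frac12\min\{|\rho|,\pi/\|A\|\}$. A \emph{concentration point} of a sequence of solutions is a point all of whose neighborhoods have $|\mu|$-mass at least $\e_0$ for infinitely many terms.

\begin{proposition}\label{comp}
Consider a sequence of solutions of systems of the form \eqref{sys}, whose symmetric matrices tend to $A$ and whose parameters tend to $\rho\notin\Gamma_A$. Assume that, uniformly along the sequence, $0\le h_i\le C$, $h_i\ge1/C$ on a fixed open set, and $\log h_i$ is bounded in $C^1$ near each concentration point. Then the sequence is bounded in $L^\infty$.
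\end{proposition}

\begin{proof}
We argue by contradiction, omit the index of the sequence, and pass to subsequences freely. Write $\mu_i=h_ie^{u_i-\ell_i}$. Since $u$ is bounded in $L^1$, Jensen's inequality gives $\ell_i\ge-C$.

\emph{Step 1: selection of discs} (compare \cite{lwz}). Let $\varrho(x)$ be the least radius with $|\mu|(B_{\varrho(x)}(x))=\e_0$. This function is $1$-Lipschitz. Choose $x_1,x_2,\dots$ successively, with $\delta_a=\varrho(x_a)$, so that $x_a$ minimizes $\varrho$ among the points satisfying $d(x,x_b)\ge\varrho(x)+\delta_b$ for all $b<a$. The discs $B_{\delta_a}(x_a)$ are disjoint, so the process stops after a bounded number of steps. Put
$$r(x)=\min_a\,(d(x,x_a)+\delta_a).$$
The first index $a$ with $d(x,x_a)<\varrho(x)+\delta_a$ satisfies $\delta_a\le\varrho(x)$. Hence $\varrho\le r\le3\varrho$.

Let $D_x=B_{r(x)/6}(x)$ and
$$W_i(x)=\frac1{2\pi}\sum_ja_{ij}\int\log\frac1{d(x,z)+r(x)}\,d\mu_j(z)+2\log r(x)-\ell_i .$$
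For $y\in D_x$, Green's formula gives
$$|u_i(y)-\ell_i+2\log r(x)-W_i(x)|\le C+\frac1{2\e_0}\int_{B_{r(x)/3}(x)}\log\frac{r(x)}{d(y,z)}\,d|\mu|(z).$$
The last disc has mass at most $\e_0$. By Jensen's inequality, as in \cite{bm},
\begin{equation}\label{bm}
C^{-1}e^{W_i(x)}\le\int_{D_x}e^{u_i-\ell_i}\le Ce^{W_i(x)},\qquad\int_{D_x}e^{2(u_i-\ell_i)}\le\frac{Ce^{2W_i(x)}}{r(x)^2}.
\end{equation}
If $\delta_1$ stays away from zero, then $\mu$ is bounded in $L^2$ and $u$ is bounded. Hence $L=\log(1/\delta_1)\to\infty$.

Since $\int_Mr^{-2}\le CL$, Vitali's lemma covers any set $E\subset M$ by $O(L)$ discs $D_x$ with $x\in E$. Therefore
\begin{equation}\label{cov}
\mu_i(E)\le CL\sup_Ee^{W_i}.
\end{equation}
Taking $E=M$ we find $\ell_i\le CL$.

\emph{Step 2: the tree.} The numbers $t_{ab}=-\lim L^{-1}\log(d(x_a,x_b)+\delta_a+\delta_b)\in[0,1]$ satisfy $t_{ac}\ge\min\{t_{ab},t_{bc}\}$ and $t_{11}=1$. Glue the intervals $[0,t_{aa}]$, the $a$-th to the $b$-th along $[0,t_{ab}]$. This gives a tree $T$ rooted at $0$. Let $(\xi|\zeta)$ be the length of the common part of the paths from the root to $\xi$ and to $\zeta$.

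For $x\in M$ choose an index $a$ realizing $r(x)$, and let $\Pi(x)$ be the point of the $a$-th interval nearest to $-L^{-1}\log r(x)$. If $b$ is the index chosen for $z$, then $d(x,z)+r(x)$ is comparable to $r(x)+r(z)+d(x_a,x_b)+\delta_a+\delta_b$. So, uniformly in $x$ and $z$,
\begin{equation}\label{gro}
-L^{-1}\log(d(x,z)+r(x))=(\Pi x|\Pi z)+o(1).
\end{equation}
Let $m=\lim\Pi_*\mu$, so that $m(T)=\rho$, and set
$$w_i(\xi)=\frac1{2\pi}\sum_ja_{ij}\int(\xi|\zeta)\,dm_j(\zeta)-2(\xi|\xi)-\lim\frac{\ell_i}L .$$
Then $w'=\nabla Q(\sigma)$ a.e., and $W_i/L=w_i\circ\Pi+o(1)$ uniformly. By \eqref{cov}, $m_i(\{w_i<0\})=0$.

\emph{Step 3: the tree is balanced.} Let $\xi$ be the point $t\in(0,t_{aa})$ of the $a$-th interval, and put $R=e^{-Lt}$. The points $x_a$ tend to a concentration point. On $\partial B_R(x_a)$ there is a point $x$ with $r(x)$ comparable to $R$, and $\Pi x\to\xi$. The first inequality in \eqref{bm} gives $W_i(x)\le C$. Hence $w\le0$ on $T$.

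Now use \eqref{gro} with $x=x_a$. For all but countably many $t$, both $\mu(B_{R/L}(x_a))$ and $\mu(B_{RL}(x_a))$ tend to $\sigma(\xi)$. In particular $|\sigma(\xi)|\ge\e_0$, and the annulus between these discs has mass $o(1)$. In isothermal coordinates apply \eqref{poh} to $X=\phi((x-x_a)/R)\,(x-x_a)$, where $\phi$ is a cut-off equal to one near the origin. By \eqref{ker}, $G_X$ is uniformly bounded. It tends to $-1/2\pi$ when both points lie in $B_{R/L}(x_a)$, and to zero when one of them lies outside $B_{RL}(x_a)$. In the limit we get $Q(\sigma(\xi))=0$. Thus $\rho\in\Gamma_A$, a contradiction.
\end{proof}

\noindent\emph{Proof of Theorem \ref{th1}.} Combine Lemma \ref{gamma} and Proposition \ref{comp}. \qed

\medskip
Proposition \ref{comp} also shows that $d_\rho$ does not depend on the $h_i$.

\section{The equivalent variational formulation}\label{s3}

The usual action functional of \eqref{sys} may be strongly indefinite. In this section we replace it by a functional whose gradient is a compact perturbation of a multiple of the identity, using convex duality as in \cite{to}.

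Let $\cH$ be a Hilbert space, $F:\cH\to\R$ a continuous convex function, and $\hat A$ a bounded symmetric operator. Fix $c>\|\hat A\|_{\rm op}$ and put $B=c-\hat A$,
\begin{equation}\label{J}
K(v)=\min_z\Big\{F(v-z)+\tfrac12\langle B^{-1}z,z\rangle\Big\},\qquad J(v)=\frac{\|v\|^2}{2c}-K(v).
\end{equation}
As for any Moreau envelope, $\nabla K$ is Lipschitz, $\sigma=\nabla K(v)$ is the unique solution of $\sigma\in\partial F(v-B\sigma)$, and the minimizer is $z=B\sigma$.

\begin{lemma}\label{dual}
\emph{(i)} Let $F$ be smooth with compact gradient. Then so is $K$. The critical points of $J$ are the vectors $c\sigma$ with $\sigma=\nabla F(\hat A\sigma)$. If they form a bounded set, then $c\nabla J$ and $\sigma-\nabla F(\hat A\sigma)$ have the same degree in large balls.

\emph{(ii)} Suppose that $F(y)=\max_{f\in\mathcal M}\{\langle y,Pf\rangle-H(f)\}$, where $\mathcal M$ is a convex subset of a normed space, $H$ is convex, and $P$ is linear and continuous on $\mathcal M$. Suppose that for $y=v-B\nabla K(v)$ there is a maximizer $f(v)$, continuous in $v$, with $Pf(v)=\nabla K(v)$. Put $\cF(f)=H(f)-\frac12\langle\hat APf,Pf\rangle$. Then $\{J<b\}$ and $\{\cF<b\}$ are homotopy equivalent for every $b$.
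\end{lemma}

\begin{proof}
(i) The first two claims follow from $\nabla K(v)=\nabla F(v-B\nabla K(v))$ and the implicit function theorem. Let $g_0=\sigma-\nabla K(c\sigma)$ and $g_1=\sigma-\nabla F(\hat A\sigma)$. The monotonicity of $\nabla F$ gives $\langle g_1-g_0,Bg_0\rangle\ge0$. So the linear homotopy from $g_0$ to $g_1$ vanishes only where $g_0$ does.

(ii) We have $K(v)\ge\langle v,Pf\rangle-H(f)-\frac12\langle BPf,Pf\rangle$, with equality for $f=f(v)$. Thus
$$J(v)=\min_f\Theta(v,f),\qquad\Theta(v,f)=\frac1{2c}\|v-cPf\|^2+\cF(f),$$
and $\Theta$ is convex in each variable separately. Hence the maps $v\mapsto f(v)$ and $f\mapsto cPf$ send each sublevel into the other, and both compositions are joined to the identity by segments lying in the sublevels.
\end{proof}

We shall often use the following remark. If a semiflow on $U$ preserves $U'\subset U$ and carries every compact set into $U'$ in finite time, then the inclusion $U'\subset U$ is a weak homotopy equivalence.

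\section{The radial system}\label{s4}

Here we compute the degree of the radial problem on $N$ disjoint discs, which are coupled only through the total mass. We work in logarithmic variables. Let $\cH=L^2((0,\infty);\R^n)^N$ and $\hat A=A/2\pi$. For $y\in\cH$ put $u^a(t)=\int_0^ty^a$ and
$$F(y)=\sum_i\rho_i\log Z_i,\qquad Z_i=\sum_{a=1}^N\int_0^\infty e^{u_i^a-2t}\,dt .$$
Since $|u_i^a(t)|\le\|y\|\sqrt t$, the function $F$ is smooth and convex. Its gradient $\sigma=\nabla F(y)$ is given by
\begin{equation}\label{rad}
\sigma^a(t)=\int_t^\infty m^a,\qquad m_i^a=\rho_iZ_i^{-1}e^{u_i^a-2t}.
\end{equation}
For bounded $y$ these functions are monotone and $O(e^{-t})$, so $\nabla F$ is compact, even as a map into $L^1\cap L^2$. Let $J$ be given by \eqref{J}. In the whole section $\rho\notin\Gamma_A$.

\begin{lemma}\label{ps}
There is $c_0>0$ such that $\|\nabla J\|\ge c_0$ outside some ball.
\end{lemma}

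\begin{proof}
Otherwise there is a sequence with $\|v\|\to\infty$ and $e=v-c\sigma\to0$, where $\sigma=\nabla K(v)$. Since $\sigma$ is bounded in $L^\infty$, we have $L=\|\sigma\|_{L^1}\to\infty$. Formula \eqref{rad} holds with $y=\hat A\sigma+e$. So on each of the $N$ half-lines
$$(\log m_i)'=\partial_iQ(\sigma)+e_i,\qquad(|m|+Q(\sigma))'=m\cdot e .$$
Integrating from infinity we get $|m|+Q(\sigma)=O(\|m\|_\infty^{1/2}\|e\|)$. Hence $m$ is bounded and $|m|+Q(\sigma)\to0$ uniformly.

Moreover $|u_i(t)|\le C\min\{t,L\}+\sqrt t$. Thus $-C\le\log Z_i\le CL$ and $m_i(t)\le Ce^{CL-t}$. Join the half-lines at their origins. Along a subsequence, $\sigma(L\,\cdot)$ converges in $L^1$ to a compactly supported function $\bar\sigma$ of norm one. The measures $Lm(Lt)\,dt$ converge to a measure $\bar m$ of mass $\rho$. The functions $L^{-1}\log m_i(L\,\cdot)$ converge locally uniformly to functions $w_i\le0$.

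We have $w'=\nabla Q(\bar\sigma)$ and $\bar m_i(\{w_i<0\})=0$. Also $Q(\bar\sigma)=0$ a.e., because $m(L\,\cdot)\to0$ in $L^1$. So the closure of $\{\bar\sigma\ne0\}$ is a balanced tree of mass $\rho$, a contradiction.
\end{proof}

\begin{proposition}\label{raddeg}
The spaces $\cB_k(\rho)$ have finite dimensional homology, and the degree of $\sigma-\nabla F(\hat A\sigma)$ in a large ball of $\cH$ is
$$d_{\rm rad}(N)=1+\sum_{k\ge1}(-1)^k\binom Nke_k(\rho).$$
\end{proposition}

\begin{proof}
By Lemma \ref{ps}, $J$ satisfies the Palais--Smale condition and has a compact critical set. Fix $b<0$ below the infimum of $J$ on the ball of that lemma. We use Lemma \ref{dual}(i) and the Poincar\'e--Hopf formula, that is, the Morse relations after a Marino--Prodi perturbation \cite{ch}. They show that $\{J<b\}$ has finite dimensional homology and that
\begin{equation}\label{ph}
d_{\rm rad}(N)=1-\chi(\{J<b\}).
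\end{equation}

\emph{Step 1: a homogeneous functional.} Let $F_0(y)=\sum_i\rho_i\max_{a,\,t\geq0}(u_i^a(t)-2t)$, and let $J_0$ be the corresponding functional \eqref{J}. We have $u_i^a-2t\le-t$ for $t\ge\|y\|^2$, and $u_i^a-2t$ oscillates by at most $3$ on intervals of length $(1+\|y\|)^{-2}$. Hence $|F-F_0|\le C\log(2+\|y\|)$. The minimizers in \eqref{J} grow at most linearly in $v$, so
$$|J-J_0|\le\omega,\qquad\omega(v)=\tfrac14c_0\|v\|+C .$$
The sets $U_j=\{J+j\omega<b\}$ and $V_j=\{J_0+j\omega<b\}$ satisfy $U_3\subset V_2\subset U_1\subset V_0$.

The flow of $-\nabla J/\|\nabla J\|$ shows that the inclusions $U_3\subset U_1\subset U_0$ are weak equivalences. The dilation $v\mapsto v(\cdot/s)$, $s\ge1$, multiplies $J_0$ by $s$ and $\omega$ by at most $\sqrt s$. So the inclusions $V_2\subset V_0\subset\{J_0<0\}$ are weak equivalences too. It follows that $H_*(V_2)\to H_*(U_1)$ is both onto and injective. Thus $\{J<b\}$ and $\{J_0<0\}$ have the same homology.

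\emph{Step 2: duality.} Let $\mathcal C\subset L^1$ be the set of $N$-tuples of nonincreasing maps $\sigma^a:(0,\infty)\to[0,\infty)^n$ with $\sum\sigma^a\le\rho$. An integration by parts gives
$$F_0(y)=\max_{\sigma\in\mathcal C}\Big\{\langle y,\sigma\rangle-2\sum_a\int|\sigma^a|\Big\}.$$
The function $2\sum\int|\sigma^a|$, extended by $+\infty$ off $\mathcal C$, is convex and lower semicontinuous on $\cH$. Hence $\partial F_0(y)$ is the set of maximizers. These are supported in $[0,\|y\|^2]$, so the gradient of the envelope of $F_0$ is continuous with values in $L^1$. By Lemma \ref{dual}(ii), $\{J_0<0\}$ is homotopy equivalent to
$$X=\Big\{\sigma\in\mathcal C:\sum_aq_a>0\Big\},\qquad q_a=\int_0^\infty Q(\sigma^a).$$

\emph{Step 3: a covering.} Let $X^1\subset X$ and $\mathcal C^1\subset\mathcal C$ consist of the elements vanishing for $t>1$. A compact subset of $X$ can be deformed into $X^1$, preserving $X^1$, by removing a small tail linearly and then contracting the variable $t$. So $X^1\subset X$ is a weak equivalence.

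Let $O_a=\{\sigma\in\mathcal C^1:q_a>0\}$. Dilate the variable of $\sigma^a$ by the factor $1-s+sq_a^+/\sum_bq_b^+$, for $0\le s\le1$. This multiplies $q_a$ by the same factor. So it deforms $\bigcup O_a$ into $X^1$ and preserves $X^1$. An intersection of $k$ of the open sets $O_a$ deformation retracts on $\cB_k(\rho)$, by shrinking the other $N-k$ paths to zero.

The Mayer--Vietoris sequences and induction on $N$ now show that every $\cB_N(\rho)$ has finite dimensional homology. They also give $\chi(X)=\sum_{k\ge1}(-1)^{k-1}\binom Nke_k$. We conclude by \eqref{ph}.
\end{proof}

\section{Proof of the degree formula}\label{s5}

We shall use the standard properties of the fixed point index, including commutativity \cite{gd}, and the following known fact \cite{iv}. Let $\mathbb Z_p$ ($p$ prime) or $S^1$ act linearly and isometrically on a Banach space. Consider a completely continuous equivariant map whose fixed points in an invariant open set form a compact set. Then its index there and the index of its restriction to the invariant vectors are congruent modulo $p$ in the first case, and equal in the second.

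\medskip
\noindent\emph{Proof of Theorem \ref{th2}.} Fix a prime $p>\max\{2-\chi,|\rho|/\e_0\}$. Take a Morse function $f$ with exactly $p$ saddles, and hence $N=\chi+p$ extrema, whose value at each critical point is the index of that point. After composing $f$ with a diffeomorphism, we have $f=\text{const}\pm x_1^2\pm x_2^2$ in disjoint isothermal charts $\{|x|<4\delta\}$ around the critical points. Let $\cD_r$ be the union of the discs $\{|x|\le r\delta\}$. For small $\delta$ we have $f\le2-2\delta^2$ outside $\cD_{3/2}$.

Choose a smooth function $\psi$ with $e^\psi dV=dx$ on $\cD_3$. Let $\eta$ be a radial cut-off, the same in all charts, equal to one on $\cD_2$ and supported in $\cD_3$. Choose a smooth symmetric kernel $S$ such that, on $\cD_3\times\cD_3$, the kernel $G+S$ equals $\frac1{2\pi}\log\frac{3\delta}{|x-y|}$ for $x,y$ in the same disc and zero otherwise. For large $t$ and $s\in[0,1]$ put
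$$\mathcal T_s(u)=A(G+sS)\mu(u),\qquad\text{with the weights }h_i=h=(1-s+s\eta)e^{tf+\psi}.$$
The total index of $\mathcal T_0$ is $d_\rho$. Identity \eqref{poh} holds for the fixed points of $\mathcal T_s$, with the kernel $G+sS$. Proposition \ref{comp} can be applied to them after absorbing $e^{s(AS\mu)_i}$ in the weights.

\emph{Step 1: localization.} In this step constants do not depend on $s$ or $t$. We claim that, for fixed points of $\mathcal T_s$,
\begin{equation}\label{loc}
\max_i\int_{\{h>0\}\setminus\cD_{3/2}}e^{u_i}\le C\quad\Longrightarrow\quad|\mu|(M\setminus\cD_1)\le C'/t .
\end{equation}
Indeed, $u$ is bounded in $L^1$, so Jensen's inequality on the disc $\{|x|\le\delta\}$ around a maximum gives $\int he^{u_i}\ge C^{-1}e^{t(2-\delta^2)}$. Thus $|\mu|(M\setminus\cD_{3/2})\le Ce^{-t\delta^2}$. Next use \eqref{poh} with $X=\zeta\nabla f$, where $\zeta\ge0$ equals one on $\cD_{3/2}$ and is supported in $\cD_2$. It gives $t\int\zeta|\nabla f|^2d|\mu|\le C$, and \eqref{loc} follows.

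Let $\mathcal O_s=\{u:|\mu|(M\setminus\cD_1)<\e_0\}$. A fixed point with $|\mu|(M\setminus\cD_1)\le\e_0$ satisfies the hypothesis of \eqref{loc}, by the Brezis--Merle estimate used for \eqref{bm}. For $s=0$ every fixed point satisfies the conclusion of \eqref{loc}, by \eqref{poh} with $X=\nabla f$.

Fix $t$ large. Then no fixed point meets the boundary of $\mathcal O_s$, and all the fixed points of $\mathcal T_0$ lie in $\mathcal O_0$. Those in $\mathcal O_s$ can concentrate only in $\cD_1$, so they are bounded by Proposition \ref{comp}. Hence $d_\rho$ is the index of $\mathcal T_1$ in $\mathcal O_1$.

\emph{Step 2: symmetries.} The map $\mathcal T_1$ depends only on $u|_{\cD_3}$, so we may compute its index in $C(\cD_3;\R^n)$. There it commutes with $\mathbb Z_p\times S^1$, where $\mathbb Z_p$ permutes the saddle discs cyclically and $S^1$ rotates the other discs. Thus $d_\rho$ is congruent modulo $p$ to the index of $\mathcal T_1$ on the invariant functions in $\mathcal O_1$.

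An invariant fixed point has mass at most $|\rho|/p<\e_0$ on each saddle disc. On the other discs it is radial, hence bounded for $|x|\ge\delta$ independently of $t$. So \eqref{loc} applies, and all the invariant fixed points lie in $\mathcal O_1$ if $t$ was chosen large enough.

Now deform $h\,dV$ linearly to $dx$ on the $N$ extremal discs and to zero on the saddle discs. Invariant fixed points can concentrate only at the centers of the extremal discs, so they stay bounded by Proposition \ref{comp}. At the end of the deformation the saddle discs play no role. On the others write $|x|=3\delta e^{-\tau}$. The circular mean of the kernel is $\frac1{2\pi}\min\{\tau,\tau'\}$, so the map becomes $u\mapsto\int_0^\tau\hat A\sigma$, with $\sigma$ as in \eqref{rad}. By commutativity, its index equals that of $\sigma\mapsto\nabla F(\hat A\sigma)$ in $L^1\cap L^2$, and hence in $\cH$. We have proved that
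$$d_\rho\equiv d_{\rm rad}(\chi+p)\pmod p .$$
For $k<p$ we have $\binom{\chi+p}k\equiv\binom\chi k$ modulo $p$. By Proposition \ref{raddeg}, the two sides of the formula in Theorem \ref{th2} are congruent modulo every large prime. So they are equal. \qed

\medskip
\noindent\emph{Proof of Theorem \ref{th3}.} Let $\mathcal Z=\{(\tau,\sigma)\in S_k\times\cB_k:\sigma^a\le\tau^a\text{ for all }a\}$. We show that both projections induce isomorphisms in homology.

On a compact subset of $\cB_k$, for small $\delta$, extend $\sigma$ by zero and put
$$\tilde\sigma(t)=\frac{1-\delta}\delta\int_t^{t+\delta}\sigma,\qquad\tilde\tau^a=\tilde\sigma^a(0)+\frac1k\Big(\rho-\sum_b\tilde\sigma^b(0)\Big).$$
The map $\sigma\mapsto(\tilde\tau,\tilde\sigma)\in\mathcal Z$ is continuous, and $\tilde\sigma$ is uniformly close to $\sigma$ in $L^1$. So on compact sets this map inverts the projection $\mathcal Z\to\cB_k$ up to linear homotopies.

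In the variables $\tau$ and $\sigma_i^a/\tau_i^a$, the set $\mathcal Z$ is open in a product. Hence $\mathcal Z\to S_k$ is a Serre microfibration. Such a map is a weak equivalence if its fibers are contractible \cite[Lemma 2.2]{we}. Let $z^a$ maximize $Q$ on the box $[0,\tau^a]$. Since $a_{ij}\ge0$ for $i\neq j$,
$$Q(\sigma\vee z^a)\ge Q(\sigma)+Q(z^a)-Q(\sigma\wedge z^a)\ge Q(\sigma)\qquad\text{for }0\le\sigma\le\tau^a.$$
Replace $\sigma^a$ by $\sigma^a\vee z^a$ on $(0,s)$, with $s$ going from $0$ to $1$. Then replace it by $z^a$ on $(s,1)$, with $s$ going from $1$ to $0$. Neither operation decreases $Q$, so the fiber is contractible. \qed

\medskip
\noindent\emph{Proof of Corollary \ref{co1}.} For $\tau_2\le2$ we have $Q(\tau)>0$ if and only if $\tau_1>g(\tau_2)$, where
$$g(x)=4\pi-2x+\sqrt{16\pi^2-8\pi x}.$$
This function is decreasing and strictly concave, with $g(0)=8\pi$ and $g(1)>22$. Take $\rho_2=1$ and
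$$2g(\tfrac12)+2g(0)<\rho_1<3g(\tfrac13)+g(0).$$
Then $S_k$ is homotopy equivalent to the subset $\{\sum g(x_a)<\rho_1\}$ of the simplex $\{x\in[0,1]^k:\sum x_a=1\}$. This subset is the whole simplex for $k\le3$, and it is empty for $k\ge5$.

For $k=4$ its complement is convex, contains the barycenters of the tetrahedron and of its triangles, and misses the edges. Radial projections from these barycenters retract the subset on the union of the edges. So $e_4=4-6=-2$, and
$$d_\rho=\binom{3-\chi}3-2\binom\chi4=\binom{3-\chi}3\Big(1+\frac\chi2\Big)$$
whenever $\rho\notin\Gamma_A$. The same computation applies to all nearby $\rho\notin\Gamma_A$. \qed

\section{Proof of the main Theorem \ref{th4}}\label{s6}

We first show that non-existence makes all the sublevels of the free energy weakly contractible, and then that this is impossible in positive genus. Let $\mathcal M$ be the set of $\mu\in L^2(M;[0,\infty)^n)$ with $\int\mu=\rho$. For $\lambda\in(0,2]$ put
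$$\cF_\lambda(\mu)=\sum_i\int\mu_i\log\frac{\mu_i}{\rho_ih_i}-\frac\lambda2\sum_{i,j}a_{ij}\int\mu_iG\mu_j .$$
With $\mathsf H(\mu)=\int|\mu|\log^+|\mu|$ we have, uniformly on $\mathcal M$,
\begin{equation}\label{free}
\cF_\lambda(\mu)=\mathsf H(\mu)-\frac\lambda{4\pi}\sum_{i,j}a_{ij}\iint\log\frac1{d(x,y)}\,d\mu_i\,d\mu_j+O(1).
\end{equation}

\begin{lemma}\label{contr}
Suppose that $\rho\notin\Gamma_A$ and that \eqref{sys} has no solution. Then, for all $\lambda$ near $1$ and all $b$, the set $\{\cF_\lambda<b\}$ is nonempty and weakly contractible.
\end{lemma}

\begin{proof}
By Proposition \ref{comp} and elliptic estimates, there is no solution for any symmetric matrix near $A$. Apply Section \ref{s3} to the space of $H^1$ maps with zero mean, with the Dirichlet norm, taking $F(u)=\sum\rho_i\log\int h_ie^{u_i}$, $\hat A=\lambda A$ and $P=G$. The hypotheses of Lemma \ref{dual} follow from the Moser--Trudinger inequality. So it is enough to consider $\{J<b\}$.

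We use a deformation of the type introduced by Lucia \cite{lu}. Let $\tilde J=J+\frac\e2\|v\|^2$, with $\e$ small. A zero of a convex combination of $\nabla J$ and $\nabla\tilde J$ would give a solution for a matrix near $A$. By compactness of $\nabla K$, these combinations are therefore bounded away from zero on bounded sets. Along the flow of
$$V=-\nabla J/\|\nabla J\|-\nabla\tilde J/\|\nabla\tilde J\|$$
both functionals decrease, $J$ at the rate $\frac12\|\nabla J\|\|V\|^2$. As long as $J\ge b$, the quantity $\frac\e2\|v\|^2=\tilde J-J$ stays bounded, so this rate is bounded below. Thus the flow carries every compact set into $\{J<b\}$ in finite time.
\end{proof}

From now on $M$ has positive genus, and we fix a smooth map $\vartheta:M\to S^1=\R/2\pi\mathbb Z$ that is not null-homotopic. The distance on $S^1$ is written $|\theta-\theta'|$.

We now describe clusters abstractly. An \emph{overlap} on a compact metric space $\Omega$ is a continuous symmetric function $\kappa:\Omega^2\to[0,\infty)$ such that
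$$\kappa(\xi,\xi'')\ge\min\{\kappa(\xi,\xi'),\kappa(\xi',\xi'')\}.$$
In particular $\kappa(\xi,\xi')\le\kappa(\xi,\xi)$. Overlaps are stable under pullbacks, minima and addition of positive constants. For a nonnegative vector measure $\nu$ on $\Omega$ put
$$\cE_\lambda(\nu,\kappa)=\frac\lambda{4\pi}\sum_{i,j}a_{ij}\iint\kappa\,d\nu_i\,d\nu_j-2\int\kappa(\xi,\xi)\,d|\nu|(\xi).$$
Given a compact metric space $I$, let $Y(I,\lambda,\eta)$ be the space of pairs $(\nu,\kappa)$ on $\Omega=S^1\times I$ such that
$$\nu(\Omega)=\rho,\qquad\cE_\lambda(\nu,\kappa)>0,\qquad\kappa((\theta,y),(\theta',y'))=0\ \text{ if }|\theta-\theta'|\ge\eta .$$
We use the weak topology for $\nu$ and the uniform one for $\kappa$. This space increases with $\lambda$ and $\eta$, and $S^1$ acts on it by rotation.

Elements of $Y$ arise as follows. Suppose that $\nu$, $\kappa$ and a continuous map $\theta:I\to S^1$ are given on $I$ itself, with $\nu(I)=\rho$, $\cE_\lambda(\nu,\kappa)>0$, and $\kappa(y,y')=0$ for $|\theta(y)-\theta(y')|\ge\eta$. Place $\nu$ on the graph of $\theta$, and take on $S^1\times I$ the overlap
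$$\min\{\kappa(y,y'),\beta(s,y),\beta(s',y')\},\qquad\beta(s,y)=\|\kappa\|_\infty\big(2-|s-\theta(y)|/\eta\big)^+ .$$
This overlap equals $\kappa(y,y')$ on the band $|s-\theta(y)|\le\eta$. We obtain an element $[\theta,\nu,\kappa]\in Y(I,\lambda,5\eta)$ that depends continuously on the data.

\begin{lemma}\label{phi}
Let $\lambda<\lambda'\le2$, $\eta>0$, and let $\e>0$ be small enough. One can associate with each $\mu\in\mathcal M$, continuously, an overlap $\kappa_\mu$ on $M$ such that
\begin{equation}\label{app}
\iint\Big|\kappa_\mu-\log\frac1d\Big|\,d|\mu|\,d|\mu|\le\e\,\mathsf H(\mu)+C,\qquad
\operatorname{area}\{x:\kappa_\mu(x,x)>s\}\le Ce^{-2s}
\end{equation}
for $s\ge0$, with $C$ independent of $\mu$. Moreover, for some $b$, the formula $\Phi(\mu)=[\vartheta,\mu,\kappa_\mu]$ defines a map $\{\cF_\lambda<b\}\to Y(M,\lambda',5\eta)$.
\end{lemma}

\begin{proof}
Define $\varrho(x)$ by $\varrho+|\mu|(B_\varrho(x))=\e$. It is $1$-Lipschitz in $x$ and continuous in $\mu$. For $r\le\e/2$, every point of $\{\varrho\le r\}$ is the center of a disc of radius $r$ and mass at least $\e/2$. So this set is covered by $2|\rho|/\e$ discs of radius $2r$. Its area is at most $C_\e r^2$, and its components have diameter at most $C_\e r$.

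Fix a small $\delta\le\e/2$, put $\tau=\log^+(\delta/\varrho)$, and let
$$\kappa_\mu(x,y)=\sup_\gamma\min_\gamma\tau,$$
where $\gamma$ runs over the paths from $x$ to $y$. This is an overlap with $\kappa_\mu(x,x)=\tau(x)$, which gives the area bound in \eqref{app}. A shortest geodesic and the diameter bound give
$$\log\frac\delta{\varrho(x)+d(x,y)}\le\kappa_\mu(x,y)\le\log^+\frac{C_\e\delta}{d(x,y)}.$$
For small $\delta$, therefore, $\kappa_\mu(x,y)=0$ when $|\vartheta(x)-\vartheta(y)|\ge\eta$.

The integrand in \eqref{app} is bounded where $d\ge\varrho(x)$, and it is at most $\log(1/d)+C$ elsewhere. Apply the inequality $fs\le f\log^+f+e^s$ with $f=|\mu|(x)$ and $s=\log(1/d(x,y))$. Integrate it against $d|\mu|(y)$ on $B_{\varrho(x)}(x)$, which has mass at most $\e$, and then in $x$. This proves the first bound in \eqref{app}.

The same inequality with $s=2\tau/(1+\e)$ gives $2\int\tau\,d|\mu|\le(1+\e)\mathsf H+C$. By \eqref{free} and \eqref{app},
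$$\cE_{\lambda'}(\mu,\kappa_\mu)\ge\frac{\lambda'}\lambda(\mathsf H-\cF_\lambda)-(1+\e+\|A\|\e)\mathsf H-C .$$
For small $\e$ this is positive when $\cF_\lambda$ is negative enough.
\end{proof}

Next we consider finitely many particles. Let $[N]=\{1,\dots,N\}$, and let $m=\sum m_a\delta_a$ be a vector measure of mass $\rho$ on $[N]$ with $|m_a|\le4\pi/\|A\|$ for all $a$. Let $\cW$ be the space of pairs $(\theta,\kappa)$, with $\theta\in(S^1)^N$ and $\kappa$ an overlap on $[N]$, such that
$$\cE_\lambda(m,\kappa)>0,\qquad\kappa(a,b)=0\ \text{ if }|\theta_a-\theta_b|\ge\eta .$$
Let $U\subset M^N$ be the set of $N$-tuples of distinct points. The next statement is the only place where we use that $\vartheta$ is not null-homotopic. Its proof is in the Appendix.

\begin{proposition}\label{hodge}
Let $\eta\le1$. One can associate with each $x\in U$, continuously, an overlap $\kappa^x$ on $[N]$ with the following properties.

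\emph{(i)} $\kappa^x(a,b)=-\log d(x_a,x_b)+O(1)$ for $a\ne b$, uniformly on $U$, and $\kappa^x(a,b)=0$ if $|\vartheta(x_a)-\vartheta(x_b)|\ge\eta$.

\emph{(ii)} For $L>0$ let $U_L=\{x\in U:\cE_\lambda(m,\kappa^x)>L\}$, and let $\mathsf p:U_L\to\cW$ be the map $x\mapsto((\vartheta(x_a))_a,\kappa^x)$. Then the image of $\mathsf p_*$ contains the kernel of $H_*(\cW)\to H_*((S^1)^N)$.
\end{proposition}

\begin{lemma}\label{kill}
Let $\lambda<\lambda'\le2$ and $\eta\le1$, and suppose that all the sets $\{\cF_\lambda<b\}$ are weakly contractible. Let $z\in H_q(Y(I,\lambda,\eta))$ with $q\ge1$. Then there are a space $I'$ and an equivariant map $Y(I,\lambda,\eta)\to Y(I',\lambda',5\eta)$ that sends $z$ to zero.
\end{lemma}

\begin{proof}
We may assume that $I$ is path connected. Indeed, we can pass equivariantly to the cone $I\times[0,1]/I\times\{0\}$, placing $\nu$ at height one and using the overlap $\min\{\kappa,s\|\kappa\|_\infty,s'\|\kappa\|_\infty\}$, where $s,s'$ are the heights.

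\emph{Step 1: discretization.} The class $z$ is carried by a compact set $\mathcal K$. Take a path $\gamma:[0,1]\to S^1\times I$ through a fine net of points $\gamma(s_l)$, and a partition of unity $\phi_l$ supported near these points. For small $\delta$ consider the probability measures
$$\delta\,ds+\frac{1-\delta}{\rho_i}\sum_l\Big(\int\phi_l\,d\nu_i\Big)\delta_{s_l}\qquad\text{on }[0,1].$$
Their quantiles of orders $1/N_0,2/N_0,\dots,1$ depend continuously on $\nu$. Map these quantiles by $\gamma$, and give each of them the mass $\rho_i/N_0$ of the $i$-th species.

We obtain $N=nN_0$ particles with fixed masses $m_a$ and continuous positions $\xi_a=(\theta_a,y_a):\mathcal K\to S^1\times I$. If the net is fine, $\delta$ is small and $N_0$ is large, then $\sum m_a\delta_{\xi_a}$ is weakly close to $\nu$, uniformly on $\mathcal K$. So the linear homotopy between these measures, with $\kappa$ fixed, stays in $Y(I,\lambda,\eta)$.

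The data $\theta_a$ and $\kappa(\xi_a,\xi_b)$ define a map $\mathcal K\to\cW$. Let $z'$ be the image of $z$. The map $(\theta_a)_a$ factors through $[0,1]^N$, so $z'$ vanishes in $H_q((S^1)^N)$. By Proposition \ref{hodge}, for every $L>0$ we have $z'=\mathsf p_*z''$ with $z''\in H_q(U_L)$.

\emph{Step 2: a comparison principle.} Put $I'=I\times[N]\times M$ and $Y'=Y(I',\lambda',5\eta)$. For each of the three factors $I_l$ we map $Y(I_l,\lambda',5\eta)$ equivariantly into $Y'$, by pulling back $\kappa$ and placing $\nu$ on a fixed slice.

Let $(\nu^1,\kappa^1)$ and $(\nu^2,\kappa^2)$ be continuous families belonging to two of the factors. Let $\varpi$ be a continuous family of measures on $S^1\times I'$ that projects to both $\nu^1$ and $\nu^2$. Suppose that
\begin{equation}\label{cmp}
\cE_{\lambda'}(\varpi,\kappa)>0\quad\text{for every overlap with }\min\{\kappa^1,\kappa^2\}\le\kappa\le\max\{\kappa^1,\kappa^2\}.
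\end{equation}
Then the two families are homotopic in $Y'$. Indeed, move $\nu^1$ linearly to $\varpi$; this does not change the energy. Then use the overlaps $\min\{\kappa^1,\kappa^2+s\}$, with $s$ decreasing from $\|\kappa^1\|_\infty$ to $0$. The same procedure applied to the second family ends at the same point.

Let $\iota(\theta,\kappa)=[\theta,m,\kappa]$ for $(\theta,\kappa)\in\cW$. Apply the principle to the family of Step 1 and to its image under $\iota$. Take $\varpi=\sum m_a\delta_{(\xi_a,a,x_0)}$, with $x_0\in M$ fixed; the two overlaps agree on its support. We find that $z$ and $\iota_*z'=(\iota\mathsf p)_*z''$ have the same image in $H_q(Y')$.

\emph{Step 3: return to the surface.} Fix $\e$ small, depending only on $A,\lambda,\lambda'$, and let $\kappa_\mu$, $b$, $\Phi$ be as in Lemma \ref{phi}. Below, constants do not depend on $x$ or $L$. For $x\in U_L$ let $\omega_a$ be the normalized area measure of the disc with center $x_a$ and radius $r_0e^{-\kappa^x(a,a)}$. Here $r_0$ is so small that $\vartheta$ oscillates by less than $\eta$ on these discs. Put
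$$\mu^x=\sum_am_a\omega_a\in\mathcal M,\qquad\Lambda=\sum_a|m_a|\kappa^x(a,a).$$
Proposition \ref{hodge}(i), the convexity of the entropy, and the area bound in \eqref{app} give, respectively,
\begin{gather*}
\iint\Big|\log\frac1d-\kappa^x(a,a')\Big|\,d\omega_a\,d\omega_{a'}\le C,\qquad\mathsf H(\mu^x)\le2\Lambda+C,\\
\int\big(\kappa_{\mu^x}(y,y)-\kappa^x(a,a)\big)^+d\omega_a(y)\le C .
\end{gather*}
By \eqref{free}, $\cF_\lambda(\mu^x)\le C-L$, which is less than $b$ for large $L$.

We now compare $\iota\mathsf p(x)$ with $\Phi(\mu^x)$. Let $\varpi$ be the sum of the images of $m_a\omega_a$ under $y\mapsto(\vartheta(y),y_0,a,y)$, with $y_0\in I$ fixed. Its projection on $S^1\times M$ is the measure of $\Phi(\mu^x)$. Its projection on $S^1\times[N]$ lies in the band where the overlap of $\iota\mathsf p(x)$ equals $\kappa^x$. So the measure of $\iota\mathsf p(x)$ can be moved linearly to this projection without changing the energy.

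For $\kappa$ as in \eqref{cmp}, the three bounds above and \eqref{app} yield
$$\cE_{\lambda'}(\varpi,\kappa)\ge\frac{\lambda'}\lambda(L+2\Lambda)-2(1+\|A\|\e)\Lambda-C\ge L-C>0 .$$
Thus $\iota\mathsf p$ is homotopic in $Y'$ to $x\mapsto\Phi(\mu^x)$. The latter map factors through the weakly contractible set $\{\cF_\lambda<b\}$, so $z$ vanishes in $H_q(Y')$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{th4}.} Suppose that there is no solution. Fix an integer $k>\|A\||\rho|$. For an $S^1$-space $Y$, let $Y_{S^1}$ be its Borel construction and let $\mathsf e\in H^2(Y_{S^1})$ be the Euler class.

We first show that $\mathsf e^k=0$ for $Y=Y(I,\lambda,\eta)$, whenever $\lambda\le2$ and $\eta\le1/k$. Let $(\nu,\kappa)\in Y$. From $\cE_\lambda>0$ and $\kappa(\xi,\xi')\le\kappa(\xi,\xi)$ it follows that some arc of length $2\eta$ has $|\nu|$-mass greater than $4\pi/\|A\|$. The Fej\'er kernel of degree $k$ is nonnegative, has mean one, and is at least $k/2$ on $[-1/k,1/k]$. So if all the numbers
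$$\int e^{\sqrt{-1}\,l\theta}\,d|\nu|,\qquad l=1,\dots,k,$$
were zero, that arc would have mass at most $2|\rho|/k<4\pi/\|A\|$. Hence these numbers define an equivariant map $Y\to\C^k\setminus\{0\}$, with weights $1,\dots,k$. The Euler class $k!\,\mathsf e^k$ of the associated vector bundle therefore vanishes.

Now choose $1<\lambda_0<\dots<\lambda_k\le2$ in the range of Lemma \ref{contr}, and put $\eta_j=5^{j-k}/k$. We construct spaces $Y_j=Y(I_j,\lambda_j,\eta_j)$ and classes $c_j\in H_{2j}((Y_j)_{S^1})$ with $\langle\mathsf e^j,c_j\rangle=1$. By Lemmas \ref{contr} and \ref{phi}, the space $Y_0=Y(M,\lambda_0,\eta_0)$ is not empty, and we let $c_0$ be the class of a point.

Given $c_j$, consider the exact Gysin sequence
$$H_{2j+2}(Y_{S^1})\xrightarrow{\ \mathsf e\,\cap\ }H_{2j}(Y_{S^1})\longrightarrow H_{2j+1}(Y),$$
which is natural in $Y$. Lemma \ref{kill} gives an equivariant map $Y_j\to Y_{j+1}$ that kills the image of $c_j$ in $H_{2j+1}(Y_j)$. So the image of $c_j$ in $H_{2j}((Y_{j+1})_{S^1})$ has the form $\mathsf e\cap c_{j+1}$, which completes the induction. For $j=k$ we get $\mathsf e^k\ne0$, a contradiction. \qed

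\section{Appendix: proof of Proposition \ref{hodge}}

We regard $M$ as a complex projective curve. A family $\cN$ of subsets of $[N]$ is \emph{nested} if any two members are disjoint or one contains the other. Its maximal members, together with the remaining singletons, form a partition $\operatorname{bl}(\cN)$ of $[N]$. We use the following two known results.

\smallskip
(FM) (Fulton--MacPherson \cite{fm}.) There is a smooth projective variety $Z\supset U$, with a morphism to $M^N$, such that $Z\setminus U$ is a simple normal crossing divisor. Its components $D_S$ are indexed by the sets $S\subset[N]$ with at least two elements. The scheme-theoretic inverse image of $\{x_a=x_b\}$ is $\sum_{S\ni a,b}D_S$. The intersection $D_\cN=\bigcap_{S\in\cN}D_S$ is nonempty exactly when $\cN$ is nested. In that case it is birational, over the partial diagonal $M^{\operatorname{bl}(\cN)}$, to the product of that diagonal with a projective space.

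\smallskip
(D) (Deligne \cite[II, \S3.2; III, \S8.3]{de}.) The Mayer--Vietoris spectral sequence of a complex variety relative to a finite union of closed subvarieties is a spectral sequence of mixed Hodge structures. The functor $\operatorname{gr}_F^0$ is exact, and on cohomology groups it is the quotient by $F^1$. If $V$ is the complement of a normal crossing divisor in a smooth projective variety $\bar V$, then $\operatorname{gr}^0_FH^q(V)=H^{0,q}(\bar V)$, and this part has weight $q$.

\medskip
\noindent\emph{Proof of Proposition \ref{hodge}. Step 1: the overlaps.} The overlaps on $[N]$ are exactly the sums $\kappa=\sum_St_S\mathbf 1_{S\times S}$ with $t_S\ge0$ and nested support. Here $t_S$ is the length of the set of levels $s\geq0$ at which $S$ is a class of the relation $\kappa>s$; it depends continuously on $\kappa$. Let $q_S$ be the value at $\sum_{a\in S}m_a$ of the function $Q$ of the matrix $\lambda A$. Then
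$$\cE_\lambda(m,\kappa)=\sum_St_Sq_S .$$
Put $\cP=\{S:q_S>0\}$. By the bound on $|m_a|$, this family contains no singleton.

Let $\cV$ be the space of pairs $(\theta,t)\in(S^1)^N\times[0,\infty)^\cP$ such that $t$ has nested support and $|\theta_a-\theta_b|<\eta$ whenever $a,b\in S$ and $t_S>0$. Let $\cV^+=\{t\ne0\}$. Shrinking $t$ retracts $\cV$ on $(S^1)^N$. Shrinking the $t_S$ with $S\notin\cP$ retracts $\cW$ on $\cV^+$. So the kernel in (ii) is the image of the boundary map $H_{*+1}(\cV,\cV^+)\to H_*(\cV^+)$.

Let $s_S$ be the canonical section of $\mathcal O(D_S)$, with a Hermitian norm such that $\|s_S\|\le1$. Put
$$t_S=\log^+(\delta/\|s_S\|):Z\to[0,\infty],\qquad\kappa^x=\sum_St_S(x)\mathbf 1_{S\times S}\quad(x\in U).$$
By (FM), $d(x_a,x_b)$ is comparable to $\prod_{S\ni a,b}\|s_S\|$. For small $\delta$ the support of $t$ is nested at every point, and (i) holds.

\emph{Step 2: reduction to an algebraic pair.} Let
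$$Z^\circ=Z\setminus\bigcup_{S\notin\cP}D_S,\qquad D^\circ=Z^\circ\cap\bigcup_{S\in\cP}D_S .$$
The functions $\vartheta(x_a)$ and $\min\{t_S,1\}$, $S\in\cP$, define a map $\bar{\mathsf p}:Z\to\cV$. The set $V=\{\sum t_Sq_S>L\}$ is an open neighborhood of $D^\circ$ in $Z^\circ$. It satisfies $V\setminus D^\circ=U_L$ and $\bar{\mathsf p}(V)\subset\cV^+$. By excision, the map
\begin{equation}\label{onto}
\bar{\mathsf p}_*:H_*(Z^\circ,D^\circ)\to H_*(\cV,\cV^+)
\end{equation}
factors through $H_*(Z^\circ,V)=H_*(U,U_L)$. On $U_L$ the maps $\bar{\mathsf p}$ and $\mathsf p$ are homotopic in $\cW$, by linear interpolation of the $t_S$. Hence (ii) follows if \eqref{onto} is onto, that is, if $\bar{\mathsf p}^*$ is injective in cohomology.

\emph{Step 3: injectivity.} Cover $\cV^+$ by the open sets $O_S=\{t_S>0\}$, $S\in\cP$, and note that $\bar{\mathsf p}(D_S)\subset O_S$. The intersection $O_\cN$ is empty unless $\cN$ is nested. If it is nested, then $O_\cN\simeq(S^1)^{\operatorname{bl}(\cN)}$: move $t$ linearly to the indicator of $\cN$, and contract the points of each block inside the short arc containing them.

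With the conventions $O_\emptyset=\cV$ and $D_\emptyset=Z$, the map $\bar{\mathsf p}$ induces a morphism of Mayer--Vietoris spectral sequences
$$E_1^{r,q}=\bigoplus_{\cN\subset\cP,\ \#\cN=r}H^q(O_\cN)\ \longrightarrow\ \tilde E_1^{r,q}=\bigoplus_{\cN\subset\cP,\ \#\cN=r}H^q(D_\cN\cap Z^\circ).$$
They converge to $H^*(\cV,\cV^+)$ and to $H^*(Z^\circ,D^\circ)$. We compose this morphism with the quotient map $\tilde E\to\operatorname{gr}_F^0\tilde E$. By (D), the $q$-th row of $\operatorname{gr}_F^0\tilde E$ has weight $q$. The differentials after $d_1$ change $q$, so this last spectral sequence degenerates at the second page.

Consider the graded algebras $R_0=H^*(S^1)$ and $R=\C\oplus H^{0,1}(M)$. By (D), (FM), the birational invariance of $H^{0,q}$ and the K\"unneth formula,
$$E_1=\bigoplus_\cN R_0^{\otimes\operatorname{bl}(\cN)},\qquad\operatorname{gr}_F^0\tilde E_1=\bigoplus_\cN R^{\otimes\operatorname{bl}(\cN)}.$$
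In both complexes $d_1$ is the alternating sum of the restrictions to partial diagonals, so it is expressed through the product of the algebra. The map between them is induced by the algebra homomorphism $R_0\to R$ that sends $[d\theta]$ to the $(0,1)$-part of $\vartheta^*[d\theta]$.

The class $\vartheta^*[d\theta]$ is real and nonzero, so its $(0,1)$-part is nonzero. Products of elements of degree one vanish in both algebras. Hence $R_0\to R$ has a left inverse that is a homomorphism of graded algebras. It follows that $E_1\to\operatorname{gr}_F^0\tilde E_1$ is a split injection of complexes, and so it is injective on the second page.

Since the target degenerates there, so does the source, and the map is injective on $E_\infty$. Therefore $E_\infty\to\tilde E_\infty$ is injective, and so is $\bar{\mathsf p}^*$. \qed

\end{document}
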